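\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\ux}{\underline{x}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Te}{\mathrm{Term}}
\DeclareMathOperator{\dv}{div}

\title[Riesz-type flows: sharp rates and ill-prepared data]{Mean-field limits of Riesz-type flows:\\ sharp rates and ill-prepared data}
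\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study first-order systems of $N$ particles in $\R^d$ whose pair potential has a singularity of order $|x|^{-s}$, $0\le s<d$, and strengthen the mean-field theorem of Nguyen, Rosenzweig and Serfaty in two ways. First, we prove the modulated-energy estimate with the optimal error $N^{s/d-1}$ without radial symmetry, superharmonicity or any extension property of the potential. The limiting velocity needs only the regularity that the continuum commutator estimate already requires. Second, we determine when the assumption of small initial modulated energy can be removed for gradient flows in dimension $d\ge2$. For $s<1$, weak convergence of the initial data (and of their logarithmic moments if $s=0$) implies mean-field convergence, with a rate. For $s\ge1$ it does not: every probability measure is a weak limit of configurations whose mass escapes to infinity at once.
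\end{abstract}

\maketitle

\section{Introduction}

\subsection{Goal and method}
We are concerned with the behavior for large $N$ of the particle system
\begin{equation}\label{sys}
\dot x_i=\frac1N\sum_{j\ne i}\M\nabla\g(x_i-x_j),\qquad i\in\{1,\dots,N\},
\end{equation}
started from pairwise distinct points $x_1^0,\dots,x_N^0\in\R^d$. The constant matrix $\M$ satisfies $\M\xi\cdot\xi\le0$ for all $\xi\in\R^d$. This includes gradient flows ($\M=-\mathbb I$) and Hamiltonian flows ($\M$ antisymmetric). The potential $\g$ is modeled on the Riesz kernel $|x|^{-s}$, $0<s<d$, or on $-\log|x|$, which we count as $s=0$. The Coulomb exponent is $s=d-2$. One expects the empirical measure $\mu_N^t\coloneqq\frac1N\sum_i\delta_{x_i^t}$ to approach a solution of
\begin{equation}\label{limeq}
\partial_t\mu+\dv(u\mu)=0,\qquad u^t\coloneqq\M\nabla(\g*\mu^t).
\end{equation}

For Lipschitz forces this follows from weak convergence at time zero \cite{Dob}. Sub-Coulombic forces can be treated in the $\infty$-Wasserstein distance if the particles are initially well separated \cite{Hau}. More singular forces were reached by Duerinckx \cite{Due} and Serfaty \cite{Ser20} by means of the \emph{modulated energy}
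\begin{equation}\label{modenergy}
F_N(\ux_N,\mu)\coloneqq\int_{(\R^d)^2\setminus\triangle}\g(x-y)\,d(\mu_N-\mu)^{\otimes2}(x,y),
\end{equation}
where $\ux_N=(x_1,\dots,x_N)$ and $\triangle$ is the diagonal. Its time derivative is at most $A_N[u^t]$, where
\begin{equation}\label{defA}
A_N[v]\coloneqq\int_{(\R^d)^2\setminus\triangle}(v(x)-v(y))\cdot\nabla\g(x-y)\,d(\mu_N-\mu)^{\otimes2}(x,y).
\end{equation}
The method therefore rests on a \emph{commutator estimate}, which bounds $A_N[v]$ by $F_N$ plus a small error. In this way Nguyen, Rosenzweig and Serfaty \cite[Theorem 1.1]{NRS} proved, for all $0\le s<d$, that
\begin{equation}\label{NRS}
F_N(\ux_N^t,\mu^t)\le\big(F_N(\ux_N^0,\mu^0)+CN^{-\beta}\big)e^{Ct}
\end{equation}
with some $\beta>0$. Their potentials are superharmonic near the origin, possibly after extension to a larger dimension. Mean-field convergence follows for \emph{well-prepared} data, meaning that $F_N(\ux_N^0,\mu^0)\to0$.

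The error in \eqref{NRS} has since been lowered to the optimal $N^{s/d-1}$. Rosenzweig and Serfaty \cite{RS} did so for the exact Riesz kernels with $s\ge d-2$. Hess-Childs, Rosenzweig and Serfaty \cite{HRS1} did so for all $s$ and a class of radial kernels, but their velocity fields must have more than $d/2$ derivatives. As pointed out in \cite{HRS2}, this leaves a gap when $s<d-2$: one known commutator estimate has the sharp error, and another has the sharp regularity.

Our first result has both. It holds for a class of potentials that strictly contains the class of \cite{NRS}. The earlier proofs use the special form of $\g$ to regularize the interaction in a way that almost decreases the energy. We use instead a plain cutoff at a radius $r$. The resulting error has no sign, but it involves only the energy at the single scale $r$, while the favorable terms control the sum of the energies over all scales. By the pigeonhole principle, the error can be absorbed for some $r$ comparable to $N^{-1/d}$.

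Our other two results concern well-preparedness. In dimension one, convexity makes it unnecessary for gradient flows, as shown by Berman and \"Onnheim \cite{BO}. In higher dimensions, every result known to us that identifies the limit of a singular flow assumes more than weak convergence at small scales. We show that for gradient flows in any dimension $d\ge2$, \emph{the assumption on the initial energy can be removed exactly when $s<1$}. In particular it can be removed for the Coulomb flow in the plane, but not in $\R^3$.

The threshold is the exponent at which a segment ceases to have finite energy. For $s<1$, a large energy forces the particles to cluster in each coordinate. We can then dilate the clusters by a vector field of small amplitude, and this shows that the dissipation is large. The excess energy is thus lost in an initial layer, before the particles have moved appreciably. For $s\ge1$ we place the particles near finitely many parallel segments, which expand at a diverging speed. Such chains are very unstable under buckling, and we select those that do not buckle by a degree argument.

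\subsection{Assumptions and main results}
Let $d\ge1$ and $0\le s<d$. Throughout, $\g\in C^\infty(\R^d\setminus\{0\})$ is real and even, and there are constants $C_n,c_0>0$ and $r_0\in(0,1]$ such that
\begin{align}
&|\nabla^{\otimes n}\g(x)|\le C_n|x|^{-s-n}&&\text{for all $n\ge1$, and also for $n=0$ if $s>0$},\label{H1}\\
&\hat\g(\xi)\ge c_0|\xi|^{s-d}&&\text{for all $\xi\ne0$},\label{H2}\\
&\g(x)\ge c_0|x|^{-s}&&\text{for $0<|x|\le r_0$, if $s>0$}.\label{H3}
\end{align}
For a vector field $v$, set
\begin{equation}\label{defnorm}
[v]\coloneqq\|\nabla v\|_{L^\infty}+\big\||\nabla|^{\frac{d-s}2}v\big\|_{L^{\frac{2d}{d-s-2}}}\indic_{s<d-2}.
\end{equation}
Fix $\Lambda\ge1$. Let $\PP_\Lambda$ be the set of probability densities bounded by $\Lambda$, with the further requirement $\int\log(1+|x|)\,d\mu<\infty$ if $s=0$. A \emph{regular solution} of \eqref{limeq} is a weakly continuous distributional solution $\mu:[0,T]\to\PP_\Lambda$ with $\int_0^T[u^t]\,dt<\infty$. The last condition is automatic if $s<d-2$ (see Section \ref{sec:Gron}).

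Let $\gamma_r\coloneqq\g(r,0,\dots,0)$ if $s=0$, and $\gamma_r\coloneqq0$ if $s>0$. We define the microscale and the corrected modulated energy by
\begin{equation}\label{defFF}
\lambda\coloneqq(N\Lambda)^{-1/d},\qquad\FF_N(\ux_N,\mu)\coloneqq F_N(\ux_N,\mu)+\frac{\gamma_\lambda}N+C_*\Lambda^{\frac sd}N^{\frac sd-1},
\end{equation}
where $C_*$ is the constant of Proposition \ref{prop:coer}.

\begin{theorem}\label{thm:main}
Assume \eqref{H1}--\eqref{H3}. Then \eqref{sys} has a unique global solution. If $\mu$ is a regular solution of \eqref{limeq}, then for $0\le t'\le t\le T$,
\begin{equation}\label{mainest}
0\le\FF_N(\ux_N^t,\mu^t)\le\FF_N(\ux_N^{t'},\mu^{t'})\exp\Big(C\int_{t'}^t[u^\tau]\,d\tau\Big).
\end{equation}
The constants $C_*$ and $C$ depend only on $d$, $s$ and the constants in \eqref{H1}--\eqref{H3}. Moreover, $\|\mu_N^t-\mu^t\|_{H^{-a}}^2\le C_a\FF_N(\ux_N^t,\mu^t)$ for every $a>d/2$. In particular, if $F_N(\ux_N^0,\mu^0)\to0$, then $\mu_N^t\rightharpoonup\mu^t$ for all $t\in[0,T]$.
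\end{theorem}

To remove the condition on the initial energy, we assume that the flow is strictly dissipative and that the force is repulsive at short range. That is, for some $\kappa>0$,
\begin{equation}\label{H4}
\M\xi\cdot\xi\le-\kappa|\xi|^2\quad(\xi\in\R^d),\qquad-x\cdot\nabla\g(x)\ge c_0|x|^{-s}\quad(0<|x|\le r_0).
\end{equation}
Let $\dist$ be the Kantorovich distance with cost $\min\{|x-y|,1\}$ if $s>0$, and with cost $\log(1+|x-y|)$ if $s=0$. For $s>0$ it metrizes weak convergence of probability measures. For $s=0$ it metrizes weak convergence together with convergence of the logarithmic moment. In both cases it is at most the $1$-Wasserstein distance. Put
\[
\ep_\delta\coloneqq\delta^{1-s}\quad\text{if }s>0,\qquad\ep_\delta\coloneqq\delta\log(1/\delta)\quad\text{if }s=0.
\]

\begin{theorem}\label{thm:ill}
Let $d\ge2$ and $0\le s<1$. Assume \eqref{H1}--\eqref{H3} and \eqref{H4}, and let $\mu$ be a regular solution of \eqref{limeq}. There are $\delta_0,C>0$, depending only on $d,s,\g,\M,\Lambda$, with the following property. For any pairwise distinct initial configuration with
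\[
\delta\coloneqq\dist(\mu_N^0,\mu^0)\le\min\{\delta_0,T\},
\]
there is a time $t_*\in[0,\delta]$ such that $\dist(\mu_N^t,\mu^t)\le C\delta$ for $t\in[0,t_*]$ and
\begin{equation}\label{illest}
\FF_N(\ux_N^t,\mu^t)\le C\ep_\delta\exp\Big(C\int_0^t[u^\tau]\,d\tau\Big)\qquad\text{for }t\in[t_*,T].
\end{equation}
In particular, if $\dist(\mu_N^0,\mu^0)\to0$, then $\mu_N^t\rightharpoonup\mu^t$ and $F_N(\ux_N^t,\mu^t)\to0$ for every $t\in(0,T]$, however large the initial energies are.
\end{theorem}

The restriction $s<1$ cannot be relaxed.

\begin{theorem}\label{thm:cex}
Let $d\ge2$, $1\le s<d$, $\g(x)=|x|^{-s}$ and $\M=-\mathbb I$. For every probability measure $\mu^0$ on $\R^d$ and every $T>0$, there are pairwise distinct initial configurations such that
\[
\mu_N^0\rightharpoonup\mu^0\qquad\text{and}\qquad\lim_{N\to\infty}\int_0^T\sup_{x\in\R^d}\mu_N^t(B(x,1))\,dt=0.
\]
In particular, for almost every $t\in[0,T]$, the sequence $\mu_N^t$ does not converge weakly to any probability measure.
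\end{theorem}

\begin{remark}
For $s>0$, no correction of smaller order than that in \eqref{defFF} makes $F_N$ nonnegative. Indeed, let $\mu$ be uniform on the unit cube, divide the cube into $N=n^d$ equal cubes $Q$, and draw one uniform point in each, independently. By \eqref{H3}, the expectation of $F_N$ is $-\sum_Q\int_{Q^2}\g(x-y)\,dx\,dy\le-cN^{s/d-1}$ for large $N$. The error in Theorem \ref{thm:main} is thus optimal in the sense of \cite{RS,HRS1}. We do not claim that the rate $\ep_\delta$ in Theorem \ref{thm:ill} is optimal.
\end{remark}

\begin{remark}
A sequence of symmetric laws is chaotic exactly when its empirical measures converge in probability to a deterministic limit \cite{Szn}. For $0<s<1$, Theorem \ref{thm:ill} therefore propagates chaos from \emph{every} $\mu^0$-chaotic sequence of laws on distinct configurations. Randomly relabeling the points in Theorem \ref{thm:cex} shows that this fails for $s\ge1$.
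\end{remark}

\subsection{Examples of potentials and related work}
Every potential that is admissible in the sense of \cite{NRS} satisfies \eqref{H1}--\eqref{H3}. For $s\le d-2$, conditions \eqref{H1} and \eqref{H2} are assumed there. For $s>d-2$, one has $\g=\G(\cdot,0)$, where $\G$ satisfies the corresponding bounds in $\R^{d+m}$. Then \eqref{H1} follows by restriction, and \eqref{H2} by integrating $\hat\G$ over the extra frequencies.

To check \eqref{H3}, test $\g$ against a positive definite mollifier supported in $B(0,r)$. The result is at least $cr^{-s}$ by \eqref{H2}, and the ball $B(0,\theta r)$ contributes $O(\theta^{d-s}r^{-s})$. So, for a fixed small $\theta$, there is $y$ with $\theta r\le|y|<r$ and $\g(y)\ge cr^{-s}/2$. The doubling assumption of \cite{NRS} gives $\g(x)\ge\g(y)$ when $|x|=\theta r/2$ and $r$ is small, which proves \eqref{H3}. Hence Theorem \ref{thm:main} contains \eqref{NRS}. It also removes the H\"older and Sobolev conditions that \cite{NRS} places on the solution when $s>d-2$.

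New examples are the kernels $|x|^{-s}\Omega(x/|x|)$ with $\Omega$ smooth, even and positive, whenever their Fourier transform is positive. One such kernel is $|x|^{-s}+|Bx|^{-s}$, for any invertible matrix $B$. When $s=d-2$, a kernel of this form is superharmonic only if $\Omega$ is constant. Another example is the planar kernel $-\log|x|+b\,x_1^2/|x|^2$, $|b|<1$, which comes from the theory of dislocations \cite{CMMRSV}. All of these satisfy the condition on $\g$ in \eqref{H4}.

For the exact Riesz kernel with $s\ge d-2$, Theorem \ref{thm:main} is the result of \cite{RS}. For $s<d-2$, it gives the optimal rate for every bounded solution, whereas \cite{HRS1} assumes $|\nabla|^{b/2}u\in L^{2d/(b-2)}$ for some $b>d$. Boundedness of $\mu$ does not imply that assumption when $s\ge\frac d2-1$, so the theorem is new even for the exact kernel. The sharpness of \eqref{defnorm} in the commutator estimate is shown in \cite{HRS2}.

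Several other results are complementary to ours. Bresch, Jabin and Wang \cite{BJW} treat general positive definite kernels on the torus, without the optimal rate. The papers \cite{JQWZ1,LR} treat Yukawa kernels and their positive superpositions, which are radial but need not be comparable to a power. The papers \cite{HRS2,JQWZ2} allow velocities that just fail to be Lipschitz, for exact kernels and well-prepared data. Nguyen and Serfaty \cite{NS} allow attractive and nonpotential forces. They assume pointwise control of the mollified initial density down to the scale $N^{-1/d}$, and for super-Coulombic forces their time interval shrinks with $N$.

We use the continuum commutator estimate of \cite{NRS} without reproving it. The idea of truncating the potential, rather than smearing the charges, comes from \cite{BJW,HRS1}, and the regularization in \cite{BJW} also gains a small factor by using many scales. The plan of Section \ref{sec:ill}, which is to bound the excess energy by the dissipation and deduce that the solution quickly becomes well prepared, was used by Serfaty \cite{Ser07} for a bounded number of Ginzburg--Landau vortices. In Section \ref{sec:cex} we average over projections as in Kaufman \cite{Kau}; see \cite{CT} for the version with cones. The shooting argument there is of Wa\.zewski type.

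\subsection{Organization of the article}
Section \ref{sec:ME} proves that the modulated energy is coercive, and Section \ref{sec:comm} proves the sharp commutator estimate. Theorem \ref{thm:main} follows in Section \ref{sec:Gron}. Theorems \ref{thm:ill} and \ref{thm:cex} are proved in Sections \ref{sec:ill} and \ref{sec:cex}.

\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ when also $Y\lesssim X$. Constants never depend on $N$ or on the configuration unless we say so. We use $\hat f(\xi)=\int e^{-ix\cdot\xi}\,df(x)$ and abbreviate
\[
\alpha\coloneqq\tfrac{d-s}2,\qquad x_{ij}\coloneqq x_i-x_j,\qquad f\coloneqq\mu_N-\mu,\qquad K_i\coloneqq\frac1N\sum_{j\ne i}\nabla\g(x_{ij}).
\]
The energies are $E_N\coloneqq N^{-2}\sum_{i\ne j}\g(x_{ij})$ and $E(\mu)\coloneqq\int\g*\mu\,d\mu$. Pairs of indices are ordered. We denote by $\QQ_r$ the standard partition of $\R^d$ into cubes of side $r$, and by $nQ$ the closed cube concentric with $Q$ and $n$ times as large.

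\section{The modulated energy}\label{sec:ME}
In this section and the next, $\ux_N$ is any pairwise distinct configuration and $\mu\in\PP_\Lambda$. Constants do not depend on $\Lambda$. Note that $\lambda\le1$ and
\[
\Lambda^{s/d}N^{s/d-1}=\Lambda\lambda^{d-s}=\lambda^{-s}/N.
\]

\subsection{Truncation}
Fix a radial $\vartheta\in C_c^\infty(B(0,2))$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $B(0,1)$. For $r>0$, define
\[
\kk_r\coloneqq(\g-\gamma_r)\,\vartheta(\cdot/r),\qquad\g_r\coloneqq\g-\kk_r,\qquad h_r(x)\coloneqq\int_0^r\indic_{|x|\le t}\,\frac{dt}{t^{s+1}}.
\]
The function $\g_r$ is smooth and equals $\gamma_r$ on $B(0,r)$.

\begin{lemma}\label{lem:trunc}
For $r>0$ and $\xi\ne0$,
\begin{gather}
|\nabla^{\otimes n}\g_r(x)|\lesssim_n(r+|x|)^{-s-n}\quad(n\ge1),\qquad|\kk_r|\lesssim h_{4r},\qquad\|\kk_r\|_{L^1}\lesssim r^{d-s},\label{tr1}\\
|\nabla^{\otimes n}\hat\g(\xi)|\lesssim_n|\xi|^{s-d-n}\quad(n\ge0),\label{symbol}\\
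\hat\g_r(\xi)\ge c_0|\xi|^{s-d}\indic_{|\xi|\le1/r}-Cr^{d-s}(1+r^2|\xi|^2)^{-\frac{d+1}2},\label{tr2}\\
\int\g_r(x-y)\,df^{\otimes2}=(2\pi)^{-d}\int\hat\g_r|\hat f|^2\,d\xi.\label{planch}
\end{gather}
If $r\le1$, then also
\begin{equation}\label{tr3}
\kk_r\ge c\,h_r-Cr^{-s}\indic_{B(0,2r)}.
\end{equation}
\end{lemma}

\begin{proof}
If $s=0$, then \eqref{H1} and evenness give $|\g(x)-\gamma_r|\lesssim1+|\log(|x|/r)|$. With this remark, \eqref{tr1} follows from \eqref{H1} and the product rule.

By \eqref{tr1}, $|\nabla^{\otimes n}\hat\kk_r|\lesssim r^{d-s+n}$. The derivatives of order $d+n+1$ of $x^{\otimes n}\g_r(x)$ are $O((r+|x|)^{-s-d-1})$, so $|\nabla^{\otimes n}\hat\g_r(\xi)|\lesssim r^{-s-1}|\xi|^{-d-n-1}$. Taking $r=1/|\xi|$ gives \eqref{symbol}. For \eqref{tr2}, use \eqref{H2} and the bound on $\hat\kk_r$ when $|\xi|\le1/r$, and the bound on $\hat\g_r$ otherwise.

Next, we claim that
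\begin{equation}\label{inversion}
\g_r(x)-\gamma_r=(2\pi)^{-d}\int\hat\g_r(\xi)\big(\cos(x\cdot\xi)-1\big)\,d\xi.
\end{equation}
The integral of the modulus of the integrand is $O_r(1+\indic_{s=0}\log(1+|x|))$. The difference of the two sides has spectrum in $\{0\}$, so it is a polynomial. It grows at most logarithmically and vanishes at the origin, so it is zero. Since $f$ has total mass zero, \eqref{planch} follows by Fubini's theorem.

For $s>0$, we have $\g(x)\ge c_0|x|^{-s}-C$ everywhere, which gives \eqref{tr3}. For $s=0$, let $a=|x|\le r$. Integrate the identity \eqref{inversion} for $\g_a$ against the centered Gaussian with covariance $r^2\mathbb I$. The average of $\g_a=\g-\kk_a$ is $\gamma_r+O(1)$. Hence, by \eqref{tr2},
\[
\gamma_a-\gamma_r+O(1)=(2\pi)^{-d}\int\hat\g_a(\xi)\big(1-e^{-r^2|\xi|^2/2}\big)\,d\xi\ge c\log(r/a)-C.
\]
Since $\g(x)=\gamma_a+O(1)$, this proves \eqref{tr3} for $|x|\le r$. For $|x|>r$ it follows from \eqref{tr1}.
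\end{proof}

Splitting $\g=\g_r+\kk_r$ in \eqref{modenergy}, and restoring the diagonal in the smooth part, we obtain
\begin{equation}\label{split}
F_N+\frac{\gamma_r}N=\int\g_r(x-y)\,df^{\otimes2}+\frac1{N^2}\sum_{i\ne j}\kk_r(x_{ij})+O(\Lambda r^{d-s}).
\end{equation}

\subsection{Coerciveness and control of close pairs}
We measure the small scales by
\begin{gather*}
P(r)\coloneqq\frac{\#\{i\ne j:|x_{ij}|\le r\}}{N^2},\qquad S(r)\coloneqq\frac1{N^2}\sum_{0<|x_{ij}|\le r}|x_{ij}|^{-s},\\
I(r)\coloneqq\int_0^rP(t)\frac{dt}{t^{s+1}}=\frac1{N^2}\sum_{i\ne j}h_r(x_{ij}),
\end{gather*}
and the large scales by
\[
L(r)\coloneqq\int_{|\xi|\le1/r}|\hat f(\xi)|^2|\xi|^{s-d}\,d\xi.
\]
Every finite positive measure $\nu$ satisfies
\begin{equation}\label{cells}
\nu^{\otimes2}(\{|x-y|\le r\})\sim\sum_{Q\in\QQ_r}\nu(Q)^2\sim\int\Big(1+\frac{|x-y|}r\Big)^{-d-1}d\nu^{\otimes2}.
\end{equation}
To see this, cut each cube into boundedly many pieces of diameter at most $r$, and use $2\nu(Q)\nu(Q')\le\nu(Q)^2+\nu(Q')^2$. Applied to $\mu_N$ and $\mu$, \eqref{cells} gives
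\begin{equation}\label{cells2}
P(2r)\lesssim P(r)+\frac1N,\qquad\sum_{Q\in\QQ_r}|f|(Q)^2\lesssim P(r)+\frac1N+\Lambda r^d.
\end{equation}

\begin{proposition}\label{prop:coer}
If $C_*$ in \eqref{defFF} is large enough, depending only on $d$, $s$ and the constants in \eqref{H1}--\eqref{H3}, then
\begin{equation}\label{coer}
L(\lambda/8)+S(\lambda)+\frac{\lambda^{-s}}N+\lambda^{-s}\sum_{Q\in\QQ_\lambda}|f|(Q)^2\lesssim\FF_N(\ux_N,\mu).
\end{equation}
Moreover, $\|f\|_{H^{-a}}^2\lesssim_a\FF_N(\ux_N,\mu)$ for $a>d/2$.
\end{proposition}

\begin{proof}
Let $r\le\lambda/8$. The last term of \eqref{tr2} is a multiple of the Fourier transform of $r^{-s}e^{-|x|/r}$. So \eqref{planch} gives
\[
\int\g_r(x-y)\,df^{\otimes2}\ge cL(r)-Cr^{-s}\int e^{-|x-y|/r}\,d|f|^{\otimes2}.
\]
Insert this and \eqref{tr3} into \eqref{split}. By \eqref{cells}, \eqref{cells2} and $\Lambda r^d\le1/N$, we get
\begin{equation}\label{crude}
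F_N+\frac{\gamma_r}N\ge c\big(L(r)+I(r)\big)-Cr^{-s}\Big(P(r)+\frac1N\Big).
\end{equation}

We next show that $L(r)$ controls the pairs at distances between $r$ and $2\lambda$. Choose a Schwartz function $\phi\ge\indic_{B(0,1)}$ with $0\le\hat\phi\lesssim\indic_{B(0,1)}$. A multiple of $\hat\psi^2$ will do, where $\psi\ge0$ is an even bump supported in $B(0,1/2)$. Since $\phi$ is positive definite and $\mu_N=f+\mu$,
\[
P(t)\le\int\phi\Big(\frac{x-y}t\Big)d\mu_N^{\otimes2}\le2\int\phi\Big(\frac{x-y}t\Big)\big(df^{\otimes2}+d\mu^{\otimes2}\big)\lesssim t^d\int_{|\xi|\le1/t}|\hat f|^2\,d\xi+\Lambda t^d.
\]
Integrate over $[r,2\lambda]$ against $t^{-s-1}dt$. Since $s<d$, this gives $I(2\lambda)-I(r)\lesssim L(r)+\lambda^{-s}/N$. Hence \eqref{crude} improves to
\begin{equation}\label{crude2}
F_N+\frac{\gamma_r}N\ge c'\big(L(\lambda/8)+I(2\lambda)\big)-C'r^{-s}P(r)-C'\frac{r^{-s}}N,
\end{equation}
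with $c',C'$ independent of $r\in(0,\lambda/8]$.

Now we choose $r$. Let $R\coloneqq e^{2C'/c'}$. The integral of $r^{-s}P(r)$ against $dr/r$ over $[\lambda/(8R),\lambda/8]$ is at most $I(2\lambda)$, which is finite. So some $r$ in this interval satisfies
\[
C'r^{-s}P(r)\le\frac{C'I(2\lambda)}{\log R}=\frac{c'}2I(2\lambda).
\]
For this $r$ we have $r^{-s}+|\gamma_r-\gamma_\lambda|\lesssim\lambda^{-s}$. Also $S(\lambda)\lesssim I(2\lambda)$. Thus \eqref{crude2} bounds the first three terms of \eqref{coer} once $C_*$ is large. The fourth is bounded by \eqref{cells2}, because $\lambda^{-s}P(\lambda)\le S(\lambda)$.

Finally, the frequencies $|\xi|\le1/\lambda$ contribute at most $CL(\lambda)$ to $\|f\|_{H^{-a}}^2$. For $t\le\lambda$,
\[
t^d\int_{|\xi|\le1/t}|\hat f|^2\,d\xi\lesssim\int e^{-|x-y|/t}\,df^{\otimes2}\le\int e^{-|x-y|/\lambda}\,d|f|^{\otimes2}\lesssim\FF_N.
\]
Multiplying by $t^{2a-d}$ and summing over $t=2^{-j}\lambda$, $j\ge0$, bounds the remaining frequencies.
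\end{proof}

\section{The renormalized commutator estimate}\label{sec:comm}
We start from the following estimate for regular densities.

\begin{proposition}[{\cite[Proposition 3.1]{NRS}}]\label{prop:NRS}
Let $\G\in C^\infty(\R^d\setminus\{0\})$ be even, with $|\nabla^{\otimes n}\G(x)|\lesssim_n|x|^{-s-n}$ for all $n\ge1$ and $|\hat\G(\xi)|\lesssim|\xi|^{s-d}$. If $s=d-2k$ for an integer $k\ge1$, assume also that $x\otimes\nabla^{\otimes(2k+1)}\G(x)$ is the kernel of a Calder\'on--Zygmund operator. Then, for every Lipschitz vector field $v$ and every Schwartz function $\varphi$ whose Fourier transform vanishes near the origin,
\[
\Big|\int(v(x)-v(y))\cdot\nabla\G(x-y)\varphi(x)\varphi(y)\,dx\,dy\Big|\le C[v]\,\|\varphi\|_{\dot H^{-\alpha}}^2.
\]
The constant depends only on $d$, $s$ and the constants in these hypotheses.
\end{proposition}

We now pass to point masses, with the sharp error and with no further regularity of $v$. The point is that $[v]$ controls, in a summable way, the part of $v$ that oscillates below the microscale.

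\begin{proposition}\label{prop:comm}
For every bounded vector field $v$ with $[v]<\infty$,
\[
|A_N[v]|\lesssim[v]\,\FF_N(\ux_N,\mu).
\]
\end{proposition}

\begin{proof}
Fix a radial Schwartz function $\chi$ with $\hat\chi\in C_c^\infty(B(0,2))$ and $\hat\chi=1$ on $B(0,1)$. Write $\chi_r=r^{-d}\chi(\cdot/r)$, and set
\[
\G\coloneqq\g*\chi_\lambda,\qquad\tilde f\coloneqq f*\chi_{\lambda/4},\qquad H\coloneqq\nabla\G*f=\nabla\G*\tilde f.
\]
By \eqref{symbol}, the Littlewood--Paley piece of $\nabla^{\otimes n}\g$ at frequency $2^j$ is $O(2^{j(s+n)}(1+2^j|x|)^{-m})$ for every $m$. Summing over $j$, we find for $n\ge1$ that
\begin{equation}\label{Gbounds}
|\nabla^{\otimes n}\G(x)|\lesssim_n(\lambda+|x|)^{-s-n},\qquad|\nabla(\g-\G)(x)|\lesssim|x|^{-s-1}\Big(1+\frac{|x|}\lambda\Big)^{-d-1}.
\end{equation}
Since $\nabla\G$ is odd, bounded and continuous, $\G$ contributes $2\int v\cdot H\,df$ to \eqref{defA}. Thus $A_N[v]=\Te_1+\Te_2+\Te_3$, where
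\begin{align*}
\Te_1&\coloneqq\int_{(\R^d)^2\setminus\triangle}(v(x)-v(y))\cdot\nabla(\g-\G)(x-y)\,df^{\otimes2},\\
\Te_2&\coloneqq2\int v\cdot H\,\tilde f\,dx=\int(v(x)-v(y))\cdot\nabla\G(x-y)\tilde f(x)\tilde f(y)\,dx\,dy,\\
\Te_3&\coloneqq2\int v\cdot H\,d(f-\tilde f).
\end{align*}

\smallskip\noindent\textbf{Estimate for $\Te_1$.}
Use \eqref{Gbounds}, and separate $|x-y|\le\lambda$ from $|x-y|>\lambda$. By \eqref{cells} and \eqref{coer},
\[
|\Te_1|\lesssim\|\nabla v\|_{L^\infty}\Big(S(\lambda)+\Lambda\lambda^{d-s}+\lambda^{-s}\sum_{Q\in\QQ_\lambda}|f|(Q)^2\Big)\lesssim\|\nabla v\|_{L^\infty}\FF_N.
\]

\smallskip\noindent\textbf{Estimate for $\Te_2$.}
By \eqref{symbol} and \eqref{Gbounds}, $\G$ satisfies the hypotheses of Proposition \ref{prop:NRS} uniformly in $\lambda$. In particular, if $s=d-2k$, the kernel $x\otimes\nabla^{\otimes(2k+1)}\G$ has the standard size and smoothness bounds. Its Fourier transform is a multiple of $\nabla_\xi(\xi^{\otimes(2k+1)}\hat\G)$, which is bounded.

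Since $\tilde f\in L^1$ has mean zero, $f*(\chi_{\lambda/4}-\chi_R)\to\tilde f$ in $L^1\cap\dot H^{-\alpha}$ as $R\to\infty$. Restricting $f$ to large balls then gives approximants to which Proposition \ref{prop:NRS} applies. The kernel in $\Te_2$ is bounded, so we may pass to the limit. We obtain
\[
|\Te_2|\lesssim[v]\,\|\tilde f\|_{\dot H^{-\alpha}}^2\lesssim[v]\,L(\lambda/8)\lesssim[v]\,\FF_N.
\]

\smallskip\noindent\textbf{Estimate for $\Te_3$.}
The bounded function $(v*\chi_\lambda)\cdot H$ has compact spectrum in $B(0,4/\lambda)$, so $f-\tilde f$ annihilates it. We may therefore replace $v$ by $w\coloneqq v-v*\chi_\lambda$. Define $p,q$ by
\[
\frac1p=\frac{(\alpha-1)_+}d,\qquad\frac1p+\frac1q=\frac12,
\]
and let $\|\Phi\|_{p,\lambda}$ be the $\ell^p$ norm of $(\sup_Q|\Phi|)_{Q\in\QQ_\lambda}$. By Young's inequality for sequences, $\sum_Q|\tilde f|(Q)^2\lesssim\sum_Q|f|(Q)^2$. So H\"older's inequality and \eqref{coer} give
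\begin{equation}\label{holder}
|\Te_3|\lesssim\|w\|_{p,\lambda}\,\|H\|_{q,\lambda}\,(\lambda^s\FF_N)^{1/2}.
\end{equation}
If $\Phi$ has compact spectrum in $B(0,4/r)$, with $r\le\lambda$, and $1\le b<\infty$, we have the Plancherel--P\'olya inequality
\begin{equation}\label{PP}
\|\Phi\|_{b,\lambda}\lesssim r^{-d/b}\|\Phi\|_{L^b}.
\end{equation}
Indeed, $|\Phi|^b\lesssim|\Phi|^b*|\chi_{r/4}|$, and $\sum_Q\sup_{x\in Q}|\chi_{r/4}(x-y)|\lesssim r^{-d}$ for every $y$. We claim that
\begin{equation}\label{wH}
\|w\|_{p,\lambda}\lesssim\lambda[v],\qquad\|H\|_{q,\lambda}\lesssim\lambda^{-1-s/2}\FF_N^{1/2}.
\end{equation}
Note that $|\hat H|\lesssim|\xi|^{1-2\alpha}|\hat f|\indic_{|\xi|\le2/\lambda}$.

If $\alpha\le1$, then $(p,q)=(\infty,2)$. The first bound in \eqref{wH} holds because $v$ is Lipschitz. The second follows from \eqref{PP} and $\|H\|_{L^2}\lesssim\lambda^{\alpha-1}L(\lambda/8)^{1/2}$.

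If $\alpha>1$, write $w=\sum_{j\ge0}w_j$, where $w_j=v*(\chi_{r_j/2}-\chi_{r_j})$ and $r_j=2^{-j}\lambda$. Bernstein's inequality gives $\|w_j\|_{L^p}\lesssim r_j^\alpha[v]$. Since $\alpha-d/p=1$, \eqref{PP} gives $\|w_j\|_{p,\lambda}\lesssim r_j[v]$, and we sum over $j$. By Sobolev's inequality, $\|H\|_{L^q}\lesssim\|H\|_{\dot H^{\alpha-1}}\lesssim L(\lambda/8)^{1/2}$. Since $d/q=1+s/2$, \eqref{PP} completes the proof of \eqref{wH}.

\smallskip\noindent\textbf{Conclusion.}
When \eqref{wH} is inserted into \eqref{holder}, the powers of $\lambda$ cancel. Thus all three terms are $O([v]\FF_N)$.
\end{proof}

\section{The Gronwall argument}\label{sec:Gron}
We first verify that $[u^t]$ is finite for bounded densities when $s<d-2$. By \eqref{H1}, $\|\nabla u^t\|_{L^\infty}\lesssim|\M|\Lambda^{(s+2)/d}$. Let $p=\frac{2d}{d-s-2}$. Then \eqref{symbol}, Mikhlin's theorem and the Hardy--Littlewood--Sobolev inequality give
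\[
\||\nabla|^\alpha u^t\|_{L^p}\lesssim|\M|\,\||\nabla|^{1-\alpha}\mu^t\|_{L^p}\lesssim|\M|\,\|\mu^t\|_{L^{p/2}}\le|\M|\Lambda^{(s+2)/d}.
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
Along \eqref{sys},
\begin{equation}\label{dissip}
\dot E_N=\frac2N\sum_i\M K_i\cdot K_i\le0,
\end{equation}
and $\g(x)\to+\infty$ as $x\to0$, by \eqref{tr3}. If $s>0$, then $\g$ is bounded below, so the particles stay uniformly separated. If $s=0$, then $\frac d{dt}\sum_i|x_i|^2=\frac1N\sum_{i\ne j}x_{ij}\cdot\M\nabla\g(x_{ij})$ is bounded for fixed $N$. So the particles stay bounded, and hence separated, on bounded time intervals. In both cases the solution is global.

We claim that
\begin{equation}\label{energyineq}
F_N(\ux_N^t,\mu^t)-F_N(\ux_N^{t'},\mu^{t'})\le\int_{t'}^tA_N[u^\tau]\,d\tau.
\end{equation}
This is \cite[Lemma 2.1]{Ser20}, and we check that it holds at our level of regularity. Let $\rho_\eta$, $\eta\le1$, be an even compactly supported mollifier, and set $\g^\eta=\g*\rho_\eta$. Then $|\nabla\g^\eta(x)|\lesssim(\eta+|x|)^{-s-1}$. Hence $|u*\rho_\eta|\lesssim_{\Lambda,\M}\eta^{-1}$, and optimizing in $\eta$ gives
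\[
\|u\|_{L^\infty}^2\lesssim_{\Lambda,\M}1+\|\nabla u\|_{L^\infty}.
\]
In particular $\mu^t$ is the image of $\mu^0$ under the flow of $u$, which moves points by a bounded distance. If $F_N^\eta$ and $A_N^\eta$ are defined with $\g^\eta$ in place of $\g$, differentiation along the two flows gives
\[
\frac d{dt}F_N^\eta=A_N^\eta[u]+\frac2N\sum_i\big(\dot x_i-u(x_i)\big)\cdot w_i^\eta,\qquad w_i^\eta\coloneqq(\nabla\g^\eta*f)(x_i).
\]
We integrate in time and let $\eta\to0$ with $N$ fixed. Then $F_N^\eta\to F_N$. The integrand of $A_N^\eta[u]$ is dominated by $C\|\nabla u\|_{L^\infty}|x-y|^{-s}$, so this term also converges.

For the last term, put $z_i=\dot x_i-u(x_i)$. Then $\M w_i^\eta\to z_i$, and both are bounded by $\|u\|_{L^\infty}$ plus a constant depending on the trajectory. The sign condition on $\M$ implies $\ker\M=\ker\M^{\mathsf T}$. So $\M$ is invertible on its range $(\ker\M)^\perp$, which contains $z_i$. If $\M^+$ denotes this inverse, then
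\[
z_i\cdot w_i^\eta=z_i\cdot\M^+\M w_i^\eta\longrightarrow z_i\cdot\M^+z_i\le0.
\]
The convergence is dominated, since $\|u\|_{L^\infty}^2$ is integrable in time. This proves \eqref{energyineq}.

The difference $\FF_N-F_N$ is constant in time. So \eqref{mainest} follows from \eqref{energyineq}, Proposition \ref{prop:comm} and Gronwall's lemma. The other assertions follow from Proposition \ref{prop:coer}.
\end{proof}

\section{Ill-prepared data}\label{sec:ill}
In this section $d\ge2$, $0\le s<1$, and \eqref{H4} holds. Constants may depend on $\g$, $\M$ and $\Lambda$. Set
\[
D\coloneqq\Big(\frac1N\sum_i|K_i|^2\Big)^{1/2},
\]
so that $\dot E_N\le-2\kappa D^2$ by \eqref{dissip}. Our aim is a superlinear lower bound for $D$ in terms of the excess energy. Until Section \ref{ssec:layer}, the configuration is arbitrary and there is no dynamics.

\subsection{A local virial inequality}
We begin with a map of small amplitude whose increments agree with those of the identity on most close pairs.

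\begin{lemma}\label{lem:field}
Let $x_1,\dots,x_n\in\R^d$ and $\rho>0$. There is a $1$-Lipschitz map $\psi:\R^d\to\R^d$ with $|\psi|\le2\sqrt d\rho$ such that, for every $t>0$,
\[
\#\{(i,j):|x_{ij}|\le t,\ \psi(x_i)-\psi(x_j)\ne x_{ij}\}\le4d\,n(n-1)\,\frac t\rho.
\]
\end{lemma}

\begin{proof}
We may assume $n\ge2$. Fix a coordinate, and list its values at the $n$ points as $z_1\le\dots\le z_n$. For integers $a<b$, call the interval $[a,b]\subset[1,n]$ dense if $z_b-z_a\le\rho(b-a)/n$. Let $Z$ be the union of the intervals $[z_a,z_b]$ over all dense $[a,b]$.

Choose a minimal family of dense intervals with the same union as all of them. It generates the same set $Z$. By minimality, no point lies in three of its members, so their lengths add up to at most $2n$. Hence $|Z|\le2\rho$.

Define the corresponding component of $\psi$ to be the function $z\mapsto|Z\cap(-\infty,z]|$ of that coordinate. Its increment from $z_a$ to $z_b$ equals $z_b-z_a$ whenever $[a,b]$ is dense. So, for a pair counted in the statement, the two ranks in some coordinate differ by less than $nt/\rho$. There are at most $2dn^2t/\rho$ such pairs.
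\end{proof}

Define
\[
U(\ell)\coloneqq\ell\int_\ell^\infty P(t)\frac{dt}{t^{s+2}},\qquad J(\ell)\coloneqq I(\ell)+U(\ell).
\]
Since $P$ vanishes near zero, $J(0+)=0$. Differentiation gives $\ell J'(\ell)=U(\ell)$. Since $P$ is nondecreasing, we also have
\begin{equation}\label{Ubounds}
\ell^{-s}P(5\sqrt d\,\ell)+\frac\ell{N^2}\sum_{|x_{ij}|>\ell}|x_{ij}|^{-s-1}\lesssim U(\ell).
\end{equation}

\begin{proposition}\label{prop:virial}
There is $\beta\in(0,1/2]$ such that, for every pairwise distinct configuration,
\begin{equation}\label{virial}
\beta J(\ell)\le\ell J'(\ell)+\ell D\qquad\text{for }0<\ell\le r_0.
\end{equation}
\end{proposition}

\begin{proof}
It is enough to prove that $I(\ell)\lesssim U(\ell)+\ell D$. Let $\sigma\in(0,1)$ be a parameter. Constants do not depend on $\sigma$ until it is fixed at the end.

Take a nonnegative partition of unity $(\zeta_Q)_{Q\in\QQ_\ell}$ with $\zeta_Q$ supported in $3Q$ and $|\nabla\zeta_Q|\lesssim1/\ell$. Let $\psi_Q$ be the map of Lemma \ref{lem:field} for the $n_Q$ particles in $5Q$, with $\rho=\sigma\ell$. The field $\psi\coloneqq\sum_Q\zeta_Q\psi_Q$ satisfies $|\psi|\lesssim\sigma\ell$ and
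\begin{equation}\label{incr}
\psi(x)-\psi(y)=\sum_Q\zeta_Q(x)\big(\psi_Q(x)-\psi_Q(y)\big)+O(\sigma|x-y|).
\end{equation}

Call a pair with $0<|x_{ij}|\le\ell$ \emph{exceptional} if $\psi_Q(x_i)-\psi_Q(x_j)\ne x_{ij}$ for some $Q$ with $\zeta_Q(x_i)\ne0$. Both points then lie in $5Q$. By Lemma \ref{lem:field} and \eqref{Ubounds}, the number of exceptional pairs with $|x_{ij}|\le t$ is at most
\[
\frac{4dt}{\sigma\ell}\sum_Qn_Q(n_Q-1)\lesssim\frac t{\sigma\ell}N^2P(5\sqrt d\,\ell)\lesssim\frac t{\sigma\ell}N^2\ell^sU(\ell).
\]
Let $S_{\rm ex}$ be the part of $S(\ell)$ that comes from exceptional pairs, and define $\tau$ by $\tau^{1-s}=\sigma^2$. We multiply the last bound by $t^{-s}$ and sum over $t=2^{-j}\tau\ell$, $j\ge0$. The sum converges because $s<1$, and we get
\begin{equation}\label{Sex}
S_{\rm ex}\le S(\ell)-S(\tau\ell)+C\sigma U(\ell).
\end{equation}

Now test the forces against $\psi$. Since $\nabla\g$ is odd,
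\[
-\frac1{N^2}\sum_{i\ne j}\big(\psi(x_i)-\psi(x_j)\big)\cdot\nabla\g(x_{ij})=-\frac2N\sum_i\psi(x_i)\cdot K_i\le C\sigma\ell D.
\]
On the left, the pairs with $|x_{ij}|>\ell$ contribute $O(\sigma U(\ell))$ by \eqref{Ubounds}. The exceptional pairs contribute $O(S_{\rm ex})$ by \eqref{incr}. For the other pairs, $\psi(x_i)-\psi(x_j)=x_{ij}+O(\sigma|x_{ij}|)$, so by \eqref{H4} they contribute at least $(c_0-C\sigma)(S(\ell)-S_{\rm ex})$. Together with \eqref{Sex}, this shows that for all small $\sigma$ and all $\ell\le r_0$,
\begin{equation}\label{hole}
S(\ell)\le C\big(S(\ell)-S(\tau\ell)\big)+C\sigma\big(U(\ell)+\ell D\big).
\end{equation}

If $s>0$, fix such a $\sigma$. Then $S(\ell)-S(\tau\ell)\le(\tau\ell)^{-s}P(\ell)\lesssim U(\ell)$. Since $sI(\ell)\le S(\ell)$, we are done.

If $s=0$, then $S=P$. Write \eqref{hole} at the scale $t$, and integrate over $t\in(0,\ell)$ against $dt/t$. The first term on the right telescopes to $C\int_{\tau\ell}^\ell P(t)\,dt/t$, and $\int_0^\ell U(t)\,dt/t=J(\ell)$. Hence
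\[
I(\ell)\le C\log(1/\tau)\,U(\ell)+C\sigma\big(I(\ell)+U(\ell)+\ell D\big).
\]
We fix $\sigma$ so that $C\sigma\le1/2$, and absorb $I(\ell)$.
\end{proof}

\subsection{Excess energy and dissipation}
We next record what weak closeness alone implies. We use the bound
\begin{equation}\label{test}
\Big|\int\phi\,d(\nu-\nu')\Big|\lesssim\dist(\nu,\nu')\min\Big\{\|\phi\|_{W^{1,\infty}},\ \sup_x(1+|x-x_0|)^{s+1}|\nabla\phi(x)|\Big\},
\end{equation}
valid for any $x_0\in\R^d$. It holds because each quantity in the minimum controls the Lipschitz constant of $\phi$ for the cost defining $\dist$. For the second one, integrate $\nabla\phi$ along segments.

\begin{lemma}\label{lem:weak}
For $\mu,\mu'\in\PP_\Lambda$,
\begin{equation}\label{weak1}
|F_N(\ux_N,\mu)-E_N+E(\mu)|\lesssim\dist(\mu_N,\mu),\qquad|E(\mu)-E(\mu')|\lesssim\dist(\mu,\mu').
\end{equation}
If $\dist(\mu_N,\mu)\le\delta\le1/e$, then
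\begin{equation}\label{weak2}
P(t)+\frac1N\lesssim t^2+\delta\quad(t>0),\qquad F_N(\ux_N,\mu)\lesssim I(\delta)+\ep_\delta.
\end{equation}
\end{lemma}

\begin{proof}
Write $\g*\mu=\kk_1*\mu+\g_1*\mu$. Since $s+1<d$, we have $\kk_1\in W^{1,1}$, so the first function is bounded in $W^{1,\infty}$. The second is an average of translates of $\g_1$. By \eqref{test} and \eqref{tr1}, it follows that $|\int\g*\mu\,d(\nu-\nu')|\lesssim\dist(\nu,\nu')$. Now \eqref{weak1} follows from the identities
\[
F_N-E_N+E(\mu)=-2\int\g*\mu\,df,\qquad E(\mu)-E(\mu')=\int\g*(\mu+\mu')\,d(\mu-\mu').
\]

By monotonicity, it suffices to prove the first bound in \eqref{weak2} for $\sqrt\delta\le t\le1$. For $Q\in\QQ_t$, choose $\indic_Q\le\zeta_Q\le\indic_{3Q}$ with $|\nabla\zeta_Q|\lesssim1/t$. Applying \eqref{test} to $\sum_Q\pm\zeta_Q$ gives $\sum_Q|\int\zeta_Q\,df|\lesssim\delta/t$. Therefore
\[
\sum_Q\mu_N(Q)^2\le2\sum_Q\mu(3Q)^2+2\Big(\sum_Q\Big|\int\zeta_Q\,df\Big|\Big)^2\lesssim t^d+\frac{\delta^2}{t^2}\lesssim t^2,
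\]
and we conclude by \eqref{cells}.

For the second bound, use \eqref{split} with $r=\sqrt\delta$. By \eqref{test} and \eqref{tr1}, $\|\g_r*f\|_{W^{1,\infty}}\lesssim\delta r^{-s-2}$. A second use of \eqref{test} gives $\int\g_r(x-y)\,df^{\otimes2}\lesssim\delta^2r^{-s-2}$. Thus
\[
F_N\lesssim\delta^2r^{-s-2}+r^{d-s}+\frac{|\gamma_r|}N+I(4r).
\]
The first three terms are $O(\ep_\delta)$, since $1/N\lesssim\delta$. Finally, $I(4r)-I(\delta)\lesssim\delta\int_\delta^{4r}t^{-s-1}dt\lesssim\ep_\delta$.
\end{proof}

\begin{proposition}\label{prop:loj}
There is $A_0\ge1$ with the following property. Let $\mu\in\PP_\Lambda$ and $\dist(\mu_N,\mu)\le\delta\le\min\{r_0,1/e\}$. If $\EE\coloneqq E_N-E(\mu)\ge A_0\ep_\delta$, then
\begin{equation}\label{loj}
D\gtrsim\frac\EE\delta\Big(\frac\EE{\ep_\delta}\Big)^\beta.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{virial}, $(\ell^{-\beta}J(\ell))'\ge-\ell^{-\beta}D$. Integrating over $[\theta\delta,\delta]$, where $0<\theta<1$, we find
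\[
J(\theta\delta)\le\theta^\beta\big(J(\delta)+2\delta D\big).
\]
On the other hand, \eqref{weak2}, $P\le1$ and $s<1$ give
\[
J'(\ell)=\int_\ell^\infty P(t)\frac{dt}{t^{s+2}}\lesssim1+\delta\ell^{-s-1}\lesssim\delta\ell^{-s-1}\qquad\text{for }\ell\le\delta.
\]
Hence $J(\delta)-J(\theta\delta)\le C'\ep_\delta/\theta$, and so
\[
J(\delta)\le\theta^\beta\big(J(\delta)+2\delta D\big)+C'\ep_\delta/\theta.
\]
By Lemma \ref{lem:weak}, $\EE\lesssim J(\delta)+\ep_\delta$. If $A_0$ is large, it follows that $J(\delta)\gtrsim\EE$, and that $\theta\coloneqq2C'\ep_\delta/J(\delta)$ satisfies $\theta^\beta\le1/4$. With this choice, $J(\delta)\le8\theta^\beta\delta D$, which implies \eqref{loj}.
\end{proof}

\subsection{The initial layer}\label{ssec:layer}
\begin{proof}[Proof of Theorem \ref{thm:ill}]
Let $\EE(t)\coloneqq E_N(\ux_N^t)-E(\mu^0)$ and $\ep\coloneqq\ep_{2\delta}\sim\ep_\delta$. For a constant $A\ge A_0$, define
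\[
t_*\coloneqq\inf\{t\ge0:\EE(t)\le A\ep\ \text{ or }\ \dist(\mu_N^t,\mu^0)\ge2\delta\}.
\]
On $[0,t_*)$, Proposition \ref{prop:loj} applies with $\mu^0$ and $2\delta$ in place of $\mu$ and $\delta$. Since $-\dot\EE\ge2\kappa D^2$,
\begin{equation}\label{length}
\int_0^{t_*}D\,dt\le\int_0^{t_*}\frac{-\dot\EE}{2\kappa D}\,dt\lesssim\delta\ep^\beta\int_{A\ep}^\infty\frac{dy}{y^{1+\beta}}\lesssim\delta A^{-\beta}.
\end{equation}
This bound does not depend on the initial energy. Fix $A$ so large that $|\M|\int_0^{t_*}D\,dt\le\delta/2$.

By \eqref{loj}, $D\gtrsim\ep/\delta$ on $[0,t_*)$. So \eqref{length} gives $t_*\lesssim\delta^2/\ep=o(\delta)$, and $t_*\le\delta$ if $\delta_0$ is small. For $t\le t_*$,
\[
\dist(\mu_N^t,\mu^0)\le\delta+\frac1N\sum_i|x_i^t-x_i^0|\le\delta+|\M|\int_0^{t_*}D\,d\tau\le\frac{3\delta}2.
\]
By the definition of $t_*$, we must then have $\EE(t_*)\le A\ep$.

Since $s+1<d$, we have $\|u^t\|_{L^\infty}\lesssim1$, and so $\dist(\mu^t,\mu^0)\lesssim t$. Thus $\dist(\mu_N^t,\mu^t)\lesssim\delta$ on $[0,t_*]$, and \eqref{weak1} gives
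\[
F_N(\ux_N^{t_*},\mu^{t_*})\le\EE(t_*)+C\delta\lesssim\ep_\delta.
\]
The correction terms in \eqref{defFF} are also $O(\ep_\delta)$, because $1/N\lesssim\delta$. Applying \eqref{mainest} with $t'=t_*$ proves \eqref{illest}.
\end{proof}

\section{Failure of convergence for \texorpdfstring{$s\ge1$}{s at least 1}}\label{sec:cex}
This section proves Theorem \ref{thm:cex}. We write $x=(z,y)\in\R\times\R^{d-1}$. The system is
\[
\dot x_i=\sum_{j\ne i}a_{ij}x_{ij},\qquad a_{ij}\coloneqq\frac sN|x_{ij}|^{-s-2},
\]
which is a backward heat equation on a weighted graph. It has a maximum principle in reversed time. We therefore prescribe the coordinates $z_i$ at time $0$ and the coordinates $y_i$ at time $T$.

\subsection{The initial configurations}
By a diagonal argument, it suffices to treat a weakly dense set of measures $\mu^0$. We may thus assume that $\mu^0$ is the average of the uniform probability measures on $M$ segments $Z_k\times\{\bar y_k\}$, where the $Z_k$ are disjoint nondegenerate compact intervals and the $\bar y_k$ are distinct. Choose $\rho\in(0,1)$ with $|\bar y_k-\bar y_l|\ge3\rho$ for $k\ne l$. Constants may now depend on $\mu^0$ and $T$.

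Divide the indices into $M$ groups of size $N/M+O(1)$. Let $k(i)$ be the group of $i$, and write $i\sim j$ if $i\ne j$ and $k(i)=k(j)$. Let the $z_i^0$ of group $k$ be equally spaced in $Z_k$. Define
\[
e_i\coloneqq y_i-\bar y_{k(i)},\qquad\mathcal B\coloneqq\{e\in(\R^{d-1})^N:\max_i|e_i|\le\rho\}.
\]
The vector $e^0\in\mathcal B$ is still to be chosen. The initial points are distinct for every choice, so $e^t$ depends continuously on $(t,e^0)$.

Let $\Theta_N\coloneqq\log N$ if $s=1$, and $\Theta_N\coloneqq N^{s-1}$ if $s>1$. If we label the $z_i^0$ in increasing order, then $|z_{ij}^0|\gtrsim|i-j|/N$. Hence $E_N\lesssim\Theta_N$ at time zero, and at all later times by \eqref{dissip}. Since $\frac d{dt}\frac1N\sum_i|x_i|^2=sE_N$, we obtain
\begin{equation}\label{moment}
\frac1N\sum_i|x_i^t|^2\lesssim\Theta_N\qquad\text{for }t\in[0,T].
\end{equation}
We measure concentration by
\[
m(t)\coloneqq\max_{z\in\R}\frac1N\#\{i:z_i^t\in[z,z+1]\}.
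\]

\subsection{An a priori estimate}
\begin{proposition}\label{prop:apriori}
There is a sequence $o_N\to0$ with the following property. Suppose that $e^0\in\mathcal B$ and $0\le t_0\le\tau\le T$, that $e^\tau=0$, and that $e^t\in\mathcal B$ for $t\in[t_0,\tau]$. Then
\[
\max_i|e_i^{t_0}|+\int_{t_0}^\tau m(t)\,dt\le o_N.
\]
\end{proposition}

\begin{proof}
We work on $[t_0,\tau]$, and set
\[
B(t)\coloneqq\int_t^\tau m(t')\,dt',\qquad V\coloneqq\frac1{N^2}\sum_{i\sim j}\frac{|y_{ij}|^2}{|x_{ij}|^{s+2}}.
\]

\smallskip\noindent\textbf{Transverse motion.}
We have $\dot e_i=\sum_{j\sim i}a_{ij}(e_i-e_j)+b_i$, where $b_i$ is the contribution of the other groups. For $j$ in another group, $\rho\le|y_{ij}|\lesssim1$. Therefore
\[
|b_i|\lesssim\frac1N\sum_j(1+|z_{ij}|)^{-3}\lesssim m.
\]
At an index maximizing $|e_i|$, we have $e_i\cdot(e_i-e_j)\ge0$ for all $j$. So $\frac d{dt}\max_i|e_i|\ge-Cm$ almost everywhere. Moreover,
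\[
\frac d{dt}\frac1N\sum_i|e_i|^2=sV+\frac2N\sum_ie_i\cdot b_i.
\]
Integrating these two relations over $[t,\tau]$ and using $e^\tau=0$, we get
\begin{equation}\label{transverse}
\max_i|e_i^t|\lesssim B(t),\qquad\int_t^\tau V\,dt'\lesssim B(t)^2.
\end{equation}

\smallskip\noindent\textbf{Aligned particles have large energy.}
Fix a time, and a unit interval $Z$ that attains $m$. Some group contains a set $\mathcal G$ of $n\ge mN/M$ indices with $z_i\in Z$. These points form a set of diameter at most $3$. Let $P_{\mathcal G}$ be defined like $P$, counting only pairs in $\mathcal G$.

Let $0<r\le1$, and let $\zeta$ lie in the unit ball of $\R^{d-1}$. The numbers $z_i+\zeta\cdot y_i$, $i\in\mathcal G$, lie in $O(1/r)$ intervals of length $r$. By the Cauchy--Schwarz inequality, at least $crn^2-n$ pairs $i\ne j$ in $\mathcal G$ satisfy
\begin{equation}\label{proj}
|z_{ij}+\zeta\cdot y_{ij}|\le r.
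\end{equation}
Suppose that a pair with $|x_{ij}|>2r$ satisfies \eqref{proj} for some $\zeta$. Then $|x_{ij}|\le r+2|y_{ij}|$, so $|y_{ij}|\ge|x_{ij}|/4$. The set of such $\zeta$ therefore has measure
\[
\lesssim\frac r{|y_{ij}|}\lesssim r\frac{|y_{ij}|^2}{|x_{ij}|^3}\lesssim r\frac{|y_{ij}|^2}{|x_{ij}|^{s+2}},
\]
where we used $s\ge1$. Averaging over $\zeta$ gives
\[
P_{\mathcal G}(2r)\ge r\,(c'm^2-C'V)-\frac1N.
\]

Call the time \emph{aligned} if $2C'V\le c'm^2$, and let $\eta\in(0,1)$. At an aligned time with $m\ge\eta$, we have $P_{\mathcal G}(2r)\ge c'\eta^2r/4$ for $4/(c'\eta^2N)\le r\le1$, and $V\lesssim1$. So, if $N$ is large in terms of $\eta$,
\begin{equation}\label{longit}
\frac1{N^2}\sum_{i\ne j\in\mathcal G}\frac{z_{ij}^2}{|x_{ij}|^{s+2}}\ge s\int_0^\infty P_{\mathcal G}(r)\frac{dr}{r^{s+1}}-V\ge c_\eta\Theta_N.
\end{equation}

\smallskip\noindent\textbf{Longitudinal motion.}
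Let $\Phi(z)=\sqrt{1+z^2}$, and put
\[
W\coloneqq\frac1{N^2}\sum_{i,l}\Phi(z_i-z_l),\qquad\phi(z)\coloneqq\frac1N\sum_l\Phi'(z-z_l).
\]
Then
\[
\dot W=\frac2N\sum_i\phi(z_i)\dot z_i=\frac1N\sum_{i\ne j}a_{ij}z_{ij}\big(\phi(z_i)-\phi(z_j)\big).
\]
The function $\phi$ is increasing, so every term is nonnegative. Also $\phi'\ge2^{-3/2}m$ on $Z$. By \eqref{longit}, $\dot W\ge c_\eta'\Theta_N$ at every aligned time with $m\ge\eta$. But $0\le W\lesssim\Theta_N^{1/2}$ by \eqref{moment}, so these times have measure $O_\eta(\Theta_N^{-1/2})$.

The integral of $m$ over all aligned times is thus at most $\eta T+O_\eta(\Theta_N^{-1/2})$. Since $\Theta_N\to\infty$ and $\eta$ is arbitrary, it is bounded by a sequence $o_N'\to0$ that does not depend on $e^0$, $t_0$ or $\tau$.

\smallskip\noindent\textbf{Conclusion.}
At the other times, $m\lesssim V^{1/2}$. For $t_0\le t\le t'\le\tau$, the Cauchy--Schwarz inequality and \eqref{transverse} now give
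\[
B(t)-B(t')\le o_N'+C(t'-t)^{1/2}B(t).
\]
So $B(t)\le2B(t')+2o_N'$ whenever $t'-t\le(2C)^{-2}$. Starting from $B(\tau)=0$, a bounded number of steps gives $B(t_0)\lesssim o_N'$. By \eqref{transverse}, this proves the proposition.
\end{proof}

\subsection{The degree argument}
\begin{proof}[Proof of Theorem \ref{thm:cex}]
Take $N$ so large that $o_N<\rho$. Suppose that $e^0\in\mathcal B$ and that $e^\tau=0$ for some $\tau\in[0,T]$. Let $t_0$ be the smallest time such that $e^t\in\mathcal B$ on $[t_0,\tau]$. By Proposition \ref{prop:apriori}, $e^{t_0}$ lies in the interior of $\mathcal B$. By continuity, this forces $t_0=0$. In particular, $e^0\notin\partial\mathcal B$.

Thus the maps $e^0\mapsto e^\tau$, $0\le\tau\le T$, form a homotopy that starts from the identity and never vanishes on $\partial\mathcal B$. By the homotopy invariance of the Brouwer degree, there is $e^0\in\mathcal B$ with $e^T=0$. For this choice, Proposition \ref{prop:apriori} applies with $t_0=0$ and $\tau=T$. It gives $\max_i|e_i^0|\le o_N$, so that $\mu_N^0\rightharpoonup\mu^0$. It also gives
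\[
\int_0^T\sup_x\mu_N^t(B(x,1))\,dt\le2\int_0^Tm(t)\,dt\le2o_N.
\]
Along a subsequence, the integrand on the left tends to zero for almost every $t$. This proves the last assertion.
\end{proof}

\begin{thebibliography}{CMMRSV}

\bibitem[BO]{BO} R.~J. Berman and M. \"Onnheim, \emph{Propagation of chaos for a class of first order models with singular mean field interactions}, SIAM J. Math. Anal. 51 (2019), 159--196.

\bibitem[BJW]{BJW} D. Bresch, P.-E. Jabin and Z. Wang, \emph{Modulated free energy and mean field limit}, S\'eminaire Laurent Schwartz, EDP et applications (2019--2020).

\bibitem[CMMRSV]{CMMRSV} J.~A. Carrillo, J. Mateu, M.~G. Mora, L. Rondi, L. Scardia and J. Verdera, \emph{The ellipse law: Kirchhoff meets dislocations}, Comm. Math. Phys. 373 (2020), 507--524.

\bibitem[CT]{CT} A. Chang and X. Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc. 22 (2020), 4121--4159.

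\bibitem[Dob]{Dob} R.~L. Dobrushin, \emph{Vlasov equations}, Funct. Anal. Appl. 13 (1979), 115--123.

\bibitem[Due]{Due} M. Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016), 2269--2300.

\bibitem[Hau]{Hau} M. Hauray, \emph{Wasserstein distances for vortices approximation of Euler-type equations}, Math. Models Methods Appl. Sci. 19 (2009), 1357--1384.

\bibitem[HRS1]{HRS1} E. Hess-Childs, M. Rosenzweig and S. Serfaty, \emph{A sharp commutator estimate for all Riesz modulated energies}, arXiv:2511.13461.

\bibitem[HRS2]{HRS2} E. Hess-Childs, M. Rosenzweig and S. Serfaty, \emph{Another look at regularity in transport-commutator estimates}, C. R. Math. 364 (2026), 437--478.

\bibitem[JQWZ1]{JQWZ1} N. Jiang, Z. Qiao, J. Wu and J. Zhang, \emph{Commutator estimates uniform in the screening parameter and mean-field limits for Yukawa interactions}, arXiv:2608.22038.

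\bibitem[JQWZ2]{JQWZ2} N. Jiang, Z. Qiao, J. Wu and J. Zhang, \emph{Quantitative mean-field limits for repulsive Coulomb flows at bounded density and Riesz weak--strong stability}, arXiv:2608.16655.

\bibitem[Kau]{Kau} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika 15 (1968), 153--155.

\bibitem[LR]{LR} D. Lee and A. Rose, \emph{First-order commutator estimates for K\"all\'en--Lehmann type kernels}, arXiv:2612.16556.

\bibitem[NRS]{NRS} Q.-H. Nguyen, M. Rosenzweig and S. Serfaty, \emph{Mean-field limits of Riesz-type singular flows}, Ars Inveniendi Analytica (2022), Paper No. 4, 45 pp.

\bibitem[NS]{NS} Q.-H. Nguyen and S. Serfaty, \emph{Singular mean-field limits via a multiscale mollification metric}, arXiv:2607.10686.

\bibitem[RS]{RS} M. Rosenzweig and S. Serfaty, \emph{Sharp commutator estimates of all order for Coulomb and Riesz modulated energies}, Comm. Pure Appl. Math. 79 (2026), 207--292.

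\bibitem[Ser07]{Ser07} S. Serfaty, \emph{Vortex collisions and energy-dissipation rates in the Ginzburg--Landau heat flow, I and II}, J. Eur. Math. Soc. 9 (2007).

\bibitem[Ser20]{Ser20} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020), 2887--2935.

\bibitem[Szn]{Szn} A.-S. Sznitman, \emph{Topics in propagation of chaos}, Lecture Notes in Math. 1464, Springer, 1991, 165--251.

\end{thebibliography}
\end{document}
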